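\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\1}{\mathbb{I}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\numberwithin{equation}{section}
\begin{document}

\begin{center}
\textbf{\Large Boundary control of the cubic Schr\"odinger equation: from the nonlinear mirror image method to global exact controllability in arbitrarily short time}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}

\centerline{\bf Abstract}
Using the nonlinear mirror image method, we prove that the cubic Schr\"odinger equation on an interval can be driven exactly from any $H^1$ state to any other, in any positive time, by a single boundary control. The states may be arbitrarily large and the equation may be focusing or defocusing. The uncontrolled end carries any Dirichlet, Neumann or Robin condition. Short time global controllability on the circle, with a force supported in any open set, follows. In the defocusing case, we show that a suitable high frequency wave, sent in and reflected at the uncontrolled end, makes the state evolve faster by a fixed factor, and that this can be iterated. In the focusing case, we show that the Cauchy problem in the space direction is globally solvable for Gevrey data of any size.

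\section{Introduction}

The linear Schr\"odinger equation on an interval can be controlled from one end in any positive time; see \cite{Leb} for the general theory. It is natural to ask whether the same is true of the nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
iu_t+u_{xx}=2\nu|u|^2u\,,\qquad \nu=\pm1\,,
\end{equation}
for $0<x<\ell$, with boundary conditions
\begin{equation}\label{bc}
u_x(0,t)=\lambda\,u(0,t)\,,\qquad u(\ell,t)=h(t)\,.
\end{equation}
The function $h$ is the control. The parameter $\lambda\in\RR\cup\{\infty\}$ is fixed, and $\lambda=\infty$ stands for $u(0,t)=0$. We call the condition at $x=0$ the {\it wall condition}.

Two kinds of exact controllability results are known for NLS. The first allows any time but requires the states to be small, or close to a given solution \cite{RZ1,RZ2}. The second allows large states, which are first damped by a feedback, so that the time depends on their size. This was done with internal controls by Dehman, G\'erard and Lebeau on surfaces \cite{DGL} and by Laurent in one dimension \cite{L1}. Controlling large states in short time is a well-known open problem, see \cite{L2,CXZ}. The closest result that we know is that of Coron, Xiang and Zhang \cite{CXZ}, who use two controls to steer the density and the momentum approximately, in short time, in the semiclassical limit.

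The aim of this paper is to solve this problem for \eqref{nls}. We prove that {\it for both signs of $\nu$, every $\lambda$ and every $T>0$, any $H^1$ state can be steered exactly to any other in time $T$} (Proposition \ref{main}). To the best of our knowledge, this was not known even with controls at both ends, or on the circle.

Our tool comes from the theory of integrable boundary conditions. Sklyanin \cite{Sk} encoded such conditions in a reflection matrix and a double-row monodromy. The nonlinear mirror image method \cite{BT,DP} produces solutions on the half-line from solutions on the line that are B\"acklund transforms of their own reflections. We follow the formulation given by Caudrelier and Cramp\'e \cite{CC} for the Ablowitz--Ladik model: the reflection matrix is the value at the origin of the B\"acklund matrix, and the boundary condition becomes a folding symmetry of the scattering data. There, this is used to construct reflected solitons. Here we use the fact that the scattering data can be modified at will, as long as the symmetry is kept. Each modification gives an exact solution obeying the wall condition, and its value at $x=\ell$ is a control.

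In Section \ref{sec:control}, we reduce the problem to an approximate one. In Section \ref{sec:mirror}, we review the Riemann--Hilbert problems that we need and set up the mirror image method. These two sections adapt known arguments. Section \ref{sec:defoc} treats the defocusing equation, where the new step is the acceleration of time in Proposition \ref{accel}. Section \ref{sec:foc} treats the focusing equation, where the new step is Proposition \ref{sideways}. The results are assembled in Section \ref{sec:main}, and the last section lists some remaining questions.

\section{NLS equation on the interval and on the half-line}\label{sec:control}

\subsection{Trajectories and controls}

Let $X=H^1(0,\ell)$ and $Y=H^1(0,\infty)$, regarded as real Hilbert spaces. If $\lambda=\infty$, their elements are required to vanish at $0$. A {\it trajectory} of duration $T$ is a function $u\in C([0,T];X)$ such that
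\[
i\frac{d}{dt}\int_0^\ell u\bar\psi\,dx=\int_0^\ell\big(u_x\bar\psi_x+2\nu|u|^2u\bar\psi\big)dx+\lambda\,u(0,t)\bar\psi(0)
\]
for all $\psi$ in $X_0=\{\psi\in X:\psi(\ell)=0\}$. The last term is omitted if $\lambda=\infty$. The control is the continuous function $h=u(\ell,\cdot)$.

A trajectory is determined by its initial state and its control. Indeed, the difference $z$ of two trajectories with the same control lies in $C([0,T];X_0)\cap C^1([0,T];X_0^*)$ and satisfies $\frac{d}{dt}\|z\|_{L^2}^2\le C\|z\|_{L^2}^2$. Trajectories can be concatenated, multiplied by a constant phase, and reversed by $u\mapsto\bar u(x,T-t)$.

Let $H=-\partial_x^2$ on the half-line with the wall condition. Its form domain is the algebra $Y$. By contraction and conservation of mass and energy, $iu_t=Hu+2\nu|u|^2u$ has a global flow on $Y$, which is $C^1$ in the initial data. The restriction of such a solution to $(0,\ell)$ is a trajectory, which we call {\it free}. A finite concatenation of free trajectories is {\it piecewise free}.

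\subsection{Unique continuation}

We use the following result of Kenig, Ponce and Vega \cite[Lemma 2.1]{KPV}. Let $z\in C([0,T];L^2(\RR))$ solve $iz_t+z_{xx}=qz+F$, where $F\in L^1_tL^2_x$ and the complex potential $q$ is small enough in $L^1_tL^\infty_x$. If $z(0)=z(T)=0$, then
\begin{equation}\label{kpv}
\sup_t\|e^{\tau x}z(t)\|_{L^2}\le C\|e^{\tau x}F\|_{L^1_tL^2_x}\,,
\end{equation}
with $C$ independent of $\tau\in\RR$. The next lemma is also classical. We prove it with the Carleman weight of \cite{EKPV}.

\begin{lem}\label{uc}
Let $z\in L^2_tH^1_x$ satisfy $|iz_t+z_{xx}|\le C|z|$ in a rectangle $(x',x'')\times(t',t'')$. If $z$ vanishes in a strip along the side $x=x'$, or along the side $x=x''$, then $z=0$.
\end{lem}
\begin{proof}
We may assume that $x'=0$ and that $z=0$ for $x\ge x_1$, where $x_1<x''$. Fix $\epsilon>0$. Take a smooth function $\psi(t)\le0$ which is $0$ on $[t'+\epsilon,t''-\epsilon]$ and less than $-x_1$ near $t'$ and $t''$. Put $y=x+\psi(t)$ and $\phi=\tau y^2$. The symmetric and antisymmetric parts of $e^\phi(i\partial_t+\partial_x^2)e^{-\phi}$ are
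\[
i\partial_t+\partial_x^2+\phi_x^2\qquad\text{and}\qquad -i\phi_t-2\phi_x\partial_x-\phi_{xx}\,.
\]
Their commutator is $2\tau(\psi'-2i\partial_x)^2+2\tau y\psi''+32\tau^3y^2$. So, for $g$ supported in a fixed compact subset of $\{y>0\}$ and $\tau$ large,
\[
c\,\tau^{3/2}\|e^\phi g\|_{L^2}\le\|e^\phi(ig_t+g_{xx})\|_{L^2}\,.
\]
By mollification this applies to $g=\zeta(y)z$, where $\zeta$ is smooth, $\zeta=0$ for $y\le\epsilon$ and $\zeta=1$ for $y\ge2\epsilon$. The right-hand side is then at most $C\|e^\phi g\|_{L^2}+Ce^{4\tau\epsilon^2}$. Letting $\tau\to\infty$ gives $z=0$ where $y>2\epsilon$, and $\epsilon$ is arbitrary.
\end{proof}

\subsection{From approximate to exact controllability}

As in Rosier and Zhang \cite{RZ2}, we use the initial data outside the interval as a control.

\begin{prop}\label{open}
Let $T>0$ and let $u$ be a solution on the half-line. The states reached from $u(0)|_{(0,\ell)}$ by free trajectories of duration $T$ form a neighbourhood of $u(T)|_{(0,\ell)}$ in $X$.
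\end{prop}
\begin{proof}
Let $\cR:Y\to X$ be the restriction and $Y_e=\ker\cR$. Let $\cE:X\to Y$ be a bounded extension operator with values supported in $[0,2\ell]$. Let $\cU(t,s)$ be the real-linear flow on $Y$ of
\begin{equation}\label{lin}
iv_t=Hv+W(t)v\,,\qquad W(t)v=2\nu(2|u|^2v+u^2\bar v)\,.
\end{equation}
By the implicit function theorem, it suffices to show that $\cR\,\cU(T,0):Y_e\to X$ is onto.

{\it Compactness.} Let $\chi_1,\chi_2$ be smooth cut-offs with compact support. We claim that $\chi_1\cU(t,s)\chi_2$ is compact on $Y$ for $t\ne s$. Consider first $v=e^{-itH}\chi_2\psi$, with $\psi$ bounded in $Y$ and $t\ne0$. The odd extension of $v_x-\lambda v$ (of $v$ if $\lambda=\infty$) solves the free equation on the line, with data bounded in $L^2$ and supported in a fixed interval. By the explicit kernel, it is bounded in $C^2_{loc}$ at time $t$. Since $v$ is also bounded in $Y$, it stays in a compact subset of $H^1_{loc}$. Next,
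\[
\cU(t,s)=e^{-i(t-s)H}+\int_s^t\cU(t,\tau)\,(-iW(\tau))\,e^{-i(\tau-s)H}d\tau\,.
\]
The operator $W(\tau)$ is a norm limit of operators $W(\tau)\chi_1$. Hence $W(\tau)e^{-i(\tau-s)H}\chi_2$ is compact for $\tau\neq s$. The claim follows by dominated convergence, applied to weakly null sequences.

{\it Closed range.} For $g\in X$, the function $\psi=(1-\cE\cR)\,\cU(0,T)\cE g$ lies in $Y_e$, and
\[
\cR\,\cU(T,0)\psi=g-\cR\,\cU(T,0)\cE\;\cR\,\cU(0,T)\cE g\,.
\]
The last operator is compact. So the range contains a closed subspace of finite codimension, and is closed.

{\it Dense range.} The flow $\cU$ preserves $\im\langle v,z\rangle_{L^2}$, and extends to $Y^*$ by this duality. A functional on $X$ which annihilates the range gives $z_T\in Y^*$ such that both $z_T$ and $z_0=\cU(0,T)z_T$ annihilate $Y_e$. Let $\chi$ be a real cut-off equal to $1$ on $[0,\ell]$. Then $\chi z_0=z_0$ and $\chi z_T=z_T$, so
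\[
z_0=\mathcal Kz_0\,,\qquad \mathcal K=\chi\,\cU(0,T)\chi^2\,\cU(T,0)\chi\,.
\]
The operator $\mathcal K$ is compact on $Y$ and, by duality, on $Y^*$. Since $Y$ is dense in $Y^*$, the cokernel of $1-\mathcal K$ on $Y^*$ has dimension at most that on $Y$. Both indices are zero, so the two kernels coincide and $z_0\in Y$.

Thus $z(t)=\cU(t,0)z_0$ is in $C([0,T];Y)$, satisfies $|iz_t+z_{xx}|\le6|u|^2|z|$, and vanishes for $x>\ell$ at $t=0$ and $t=T$. Moreover $u\to0$ as $x\to\infty$, uniformly on $[0,T]$. Multiply $z$ by a cut-off which is $0$ for $x\le x_1$ and $1$ for $x\ge x_1+1$, with $x_1$ large. Then \eqref{kpv} applies, with $F$ supported in $[x_1,x_1+1]$. Letting $\tau\to+\infty$ gives $z=0$ for $x>x_1+1$. By Lemma \ref{uc}, $z=0$, so the functional is zero.
\end{proof}

Sections \ref{sec:defoc} and \ref{sec:foc} establish the following property.
\begin{quote}
{\bf (A)} For every $T>0$, every nonempty open set $O\subset X$ and every neighbourhood $O'$ of $0$ in $X$, some trajectory of duration $T$ starts in $O$ and ends in $O'$.
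\end{quote}

\begin{lem}\label{reduction}
If {\rm(A)} holds, any two states of $X$ are joined by a trajectory of any prescribed duration. If the trajectories in {\rm(A)} are piecewise free, so is this one.
\end{lem}
\begin{proof}
Let $u_0,u_1\in X$ and $T>0$. By Proposition \ref{open}, the states reachable from $u_0$ in time $T$ contain a nonempty open set $O$. By the same proposition for $u=0$ and time reversal, all states in a neighbourhood $O'$ of $0$ can be steered to $0$ in time $T$. By (A), $u_0$ can be steered to $0$ in time $3T$. Do the same for $\bar u_1$ and reverse time. The total duration $6T$ is arbitrary.
\end{proof}

\section{Lax pair and nonlinear mirror image method}\label{sec:mirror}

\subsection{Lax pair and reflection matrix}

Equation \eqref{nls} is the compatibility condition of $\Psi_x=U\Psi$, $\Psi_t=V\Psi$, where
\begin{equation}\label{lax}
U=-ik\sigma_3+Q\,,\quad V=-2ik^2\sigma_3+2kQ+i\sigma_3(Q_x-Q^2)\,,\quad Q=\mat{0}{u}{\nu\bar u}{0}.
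\end{equation}
The wall condition is equivalent to the boundary zero curvature equation \cite{Sk}
\begin{equation}\label{bzc}
V(0,t,k)K(k)=K(k)V(0,t,-k)\,,\qquad K(k)=2k\sigma_3+i\lambda\1\,.
\end{equation}
We also need $f(k)=-K_{11}/K_{22}=(2k+i\lambda)/(2k-i\lambda)$. For $\lambda=\infty$ we take $K=\1$ and $f=-1$. We write $g^*(k)=\overline{g(\bar k)}$ and $\theta=kx+2k^2t$. Note that $\theta$ is invariant under the folding $(x,k)\mapsto(-x,-k)$.

\subsection{Review of Riemann--Hilbert problems}

Let $\Sigma$ be the real line, or the union of a circle $|k|=R$ and finitely many radial rays going out from it. Given a matrix $w\in L^1\cap L^\infty(\Sigma)$, one looks for $m$ such that $m-\1$ is the Cauchy integral of an $L^2$ function and $m_+=m_-(\1+w)$. Let $C_-$ be the boundary value of the Cauchy integral on the minus side, and $C_wg=C_-(gw)$. We call $w$ {\it regular} if $1-C_w$ is invertible on $L^2(\Sigma)$. Then $m$ exists and is unique, and we put
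\begin{equation}\label{rec}
u=2i\lim_{k\to\infty}k\,m_{12}=-\frac1\pi\Big(\int_\Sigma\big(\1+(1-C_w)^{-1}C_-w\big)w\,dk\Big)_{12}\,,
\end{equation}
the limit being non-tangential to $\Sigma$. A {\it jump matrix} $J(k)$ gives the family $w=e^{-i\theta\sigma_3}(J-\1)e^{i\theta\sigma_3}$. We use the following standard facts.

\begin{itemize}
\item[(R1)] The regular $w$ form an open subset of $L^1\cap L^\infty$, on which \eqref{rec} is holomorphic. In particular, convergence to a regular family in $C^1([0,\ell];L^1\cap L^\infty)$ implies convergence of $u$ in $C^1[0,\ell]$.

\item[(R2)] Let $\nu=1$, $\Sigma=\RR$ and
\begin{equation}\label{jump}
J=\mat{1-|r|^2}{-\bar r}{r}{1},\qquad r\in L^1\,,\quad \|r\|_\infty<1\,.
\end{equation}
Then $w$ is regular. If $r$ is a Schwartz function, then $u$ is a Schwartz class solution of \eqref{nls}, $me^{-i\theta\sigma_3}$ solves its Lax pair, and $\|u(t)\|_{L^\infty}\to0$ as $t\to\infty$ \cite{BC,DZ}. The $H^2$ norm of $u$ is bounded in time, by the conservation laws \cite{FT}.

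\item[(R3)] Suppose that $\det(\1+w)=1$ and that $w$ is in $H^1$ on each arc. Suppose also that near each junction point $\1+w=G_-^{-1}G_+$, where in each local sector $G$ is the restriction of an invertible matrix holomorphic near that point. Then $1-C_w$ is Fredholm of index zero \cite{Zh}.
\end{itemize}

For $\nu=-1$ we describe jumps as follows. Let $\Sigma$ consist of a circle and of rays, including the two real ones, and be invariant under complex conjugation. A {\it unitary datum} is a function $P:\CC\setminus\Sigma\to SL_2(\CC)$ which equals $\1$ in the disc, extends holomorphically from each sector to a neighbourhood of its closure in $\CC$, and satisfies $P(\bar k)^\dagger P(k)=\1$. Its jump matrix is $J=P_-^{-1}P_+$. The jump condition on $m$ then says that
\begin{equation}\label{Phi}
\Phi=m\,e^{-i\theta\sigma_3}P^{-1}\quad\text{is entire in }k\,.
\end{equation}
The next lemma is Zhou's vanishing lemma \cite{Zh} combined with the usual dressing argument.

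\begin{lem}\label{zhou}
For a unitary datum, $w$ is regular at every real $(x,t)$ at which it is in $L^1\cap H^1$ on each arc. If moreover $(1+|k|^2)w$ is smooth in $(x,t)$ with values in $L^1\cap L^\infty$, then $u$ is a smooth solution of \eqref{nls} with $\nu=-1$, and $\Phi$ solves its Lax pair.
\end{lem}
\begin{proof}
Apply (R3) with $G=e^{-i\theta\sigma_3}Pe^{i\theta\sigma_3}$. An element of the kernel gives a Cauchy integral $m$ of an $L^2$ function satisfying \eqref{Phi}. Then $m(k)m(\bar k)^\dagger=\Phi(k)\Phi(\bar k)^\dagger$ is the Cauchy integral of its own jump, which is zero. For real $k$ this gives $\Phi=0$. So $w$ is regular.

For the solution normalised to $\1$, Liouville's theorem gives $\det m=1$ and $m(k)m(\bar k)^\dagger=\1$. It also shows that $\Phi_x\Phi^{-1}$ and $\Phi_t\Phi^{-1}$ are the polynomial parts of $-ik\,m\sigma_3m^{-1}$ and $-2ik^2m\sigma_3m^{-1}$. These are the matrices \eqref{lax} with $\nu=-1$, see e.g. \cite{FIS}.
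\end{proof}

\subsection{Double-row scattering matrix}

Let $\cD$ be the set of $\varphi\in C_c^\infty([0,\infty))$ satisfying the wall condition. Their restrictions are dense in $X$. For $\varphi\in\cD$, let $\Psi_0(x,k)$ solve $\Psi_x=U\Psi$ with potential $\varphi$ and equal $e^{-ikx\sigma_3}$ for large $x$. It is entire in $k$. Define
\begin{equation}\label{double}
s(k)=\Psi_0(0,k)=\mat{\alpha^*}{\beta}{\nu\beta^*}{\alpha},\qquad
S(k)=s(k)^{-1}K(k)s(-k)K(k)^{-1}=\mat{a}{\nu b^*}{b}{a^*}.
\end{equation}
Both matrices have determinant one. Explicitly,
\begin{align}
a(k)&=\alpha(k)\alpha^*(-k)+\nu f(k)^{-1}\beta(k)\beta^*(-k)\,,\label{a}\\
b(k)&=-\nu\big(\beta^*(k)\alpha^*(-k)+f(k)^{-1}\alpha^*(k)\beta^*(-k)\big)\,.\label{b}
\end{align}
Since $K(k)K(-k)$ is scalar, we have $S(k)^{-1}=K(k)S(-k)K(k)^{-1}$. This is the continuous counterpart of the folding symmetry in \cite{CC}. It reads
\begin{equation}\label{fold}
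a^*(-k)=a(k)\,,\qquad b(-k)=f(k)\,b(k)\,.
\end{equation}
With $r=b/a$, we put
\[
\Lambda_+=\mat{1}{0}{r}{1},\quad \Lambda_-=\mat{1}{\nu r^*}{0}{1},\quad D_+=a^{\sigma_3}\,,\quad D_-=(a^*)^{-\sigma_3}\,.
\]
Matrix multiplication shows that \eqref{fold} and $\det S=1$ imply
\begin{equation}\label{key}
\Lambda_\pm(k)\,D_\pm(k)\,K(k)\,\Lambda_\mp(-k)^{-1}=S(k)K(k)\,.
\end{equation}

\begin{lem}\label{direct}
Let $\varphi\in\cD$, $x\ge0$, and $m^0=\Psi_0\Lambda_\pm e^{ikx\sigma_3}$ for $\pm\im k\ge0$.
\begin{itemize}
\item[(i)] As $k\to\infty$, $a=1+O(1/k)$ for $\im k\ge0$, and $b=O(|k|^{-1}e^{C|\im k|})$ in $\CC$. On $\RR$, the functions $a,b$ are smooth, $a',b'\in L^2\cap L^\infty$, and $b=O(|k|^{-3})$.
\item[(ii)] As $k\to\infty$, $m^0=\1+O(1/k)$, and $2ik\,m^0_{12}\to\varphi(x)$ for $\im k>0$.
\item[(iii)] If $\nu=1$ and $\lambda\in[0,\infty]$, then $a$ has no zeros or poles for $\im k\ge0$, and $m^0$ is bounded and holomorphic off $\RR$.
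\end{itemize}
\end{lem}
\begin{proof}
By the Volterra equation, $\alpha-1$ and $\beta$ are $O(1/k)$ for $\im k\ge0$ and $O(|k|^{-1}e^{C|\im k|})$ in $\CC$. With Bernstein's inequality, this gives (i) except for the last estimate. The Riccati equation gives
\[
\frac{\beta}{\alpha}(k)=\frac{\varphi(0)}{2ik}-\frac{\varphi'(0)}{(2ik)^2}+O(|k|^{-3})\,,
\]
and hence, on $\RR$,
\[
\frac\beta\alpha(k)+f(k)\frac\beta\alpha(-k)=\frac{\varphi'(0)-\lambda\varphi(0)}{2k^2}+O(|k|^{-3})\,.
\]
For $\lambda=\infty$ the leading term is $\varphi(0)/(ik)$ instead. It vanishes in both cases, so $b=O(|k|^{-3})$ by \eqref{b}.

For $\im k\ge0$, the second column of $m^0$ is the usual Jost function, which has the stated behaviour. The first column is
\[
\frac1{a(k)}\;e^{ikx}\Psi_0(x,k)s(k)^{-1}\begin{pmatrix}\alpha^*(-k)\\-\nu f(k)^{-1}\beta^*(-k)\end{pmatrix},
\]
and $e^{ikx}\Psi_0s^{-1}=\operatorname{diag}(1,e^{2ikx})+O(1/k)$ because $x\ge0$. The lower half-plane follows by conjugation. This proves (ii).

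If $\nu=1$ and $\im k\ge0$, then $|\psi_2|^2-|\psi_1|^2$ is nonincreasing along solutions of $\psi_x=U\psi$. So $|\beta|<|\alpha|$ there. If $\lambda\in[0,\infty]$ we also have $|f^{-1}|\le1$ there, and (iii) follows from \eqref{a}.
\end{proof}

\subsection{B\"acklund matrix and folding}

Conversely, the folding symmetry forces the wall condition at all times.

\begin{lem}\label{mirror}
Let $m$ solve a Riemann--Hilbert problem for $x\in\RR$ and $t$ in an interval, and let $me^{-i\theta\sigma_3}$ solve the Lax pair of $u$. Let $D(k)=\1+O(1/k)$ be diagonal, bounded and sectionally holomorphic. Suppose that
\begin{equation}\label{B}
B(x,t,k)=m(x,t,k)\,D(k)K(k)\,m(-x,t,-k)^{-1}
\end{equation}
has no jump, and that $B(0,t,0)=K(0)$. Then $u$ satisfies the wall condition.
\end{lem}
\begin{proof}
By Liouville's theorem, $B-K$ does not depend on $k$. Hence $B(0,t,k)=K(k)$. Since $\theta$ is invariant under the folding, $B$ is a B\"acklund matrix between $u$ and its mirror image. In particular,
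\[
\partial_tB=V(x,t,k)B-BV(-x,t,-k)\,.
\]
At $x=0$ this is \eqref{bzc}.
\end{proof}

\section{Application to the defocusing equation: acceleration of time}\label{sec:defoc}

In this section $\nu=1$. We assume $\lambda\in[0,\infty]$ until Section \ref{attractive}.

\subsection{Solutions with symmetric scattering data}

We call $b\in C_c^\infty(\RR)$ {\it admissible} if $b(-k)=f(k)b(k)$. For such $b$, put
\begin{equation}\label{outer}
a(k)=\exp\Big(\frac1{2\pi i}\int_\RR\frac{\log(1+|b(y)|^2)}{y-k}\,dy\Big)\,,\qquad \im k>0\,.
\end{equation}
On $\RR$ we have $|a|^2=1+|b|^2$, and \eqref{fold} holds because $|b|$ is even. The function $r=b/a$ is in $C_c^\infty$ and $\|r\|_\infty<1$. The solution $u$ given by (R2) is also called admissible. This class is invariant under time translations, which multiply $b$ by $e^{4ik^2t}$.

\begin{lem}\label{admissible}
Admissible solutions satisfy the wall condition, and so define free trajectories. Their states at $t=0$ are dense in $X$, and each of them tends to $0$ in $X$ as $t\to\infty$.
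\end{lem}
\begin{proof}
We have $J=\Lambda_-^{-1}\Lambda_+$, so $m_\pm=\Psi\Lambda_\pm e^{i\theta\sigma_3}$ on $\RR$ with the same $\Psi$ for both signs. Take $D=D_\pm$ for $\pm\im k>0$. By \eqref{key}, both boundary values of \eqref{B} are equal to
\[
\Psi(x,t,k)\,S(k)K(k)\,\Psi(-x,t,-k)^{-1}\,.
\]
If $\lambda=0$, then $K(0)=0$. Otherwise $f(0)=-1$, so $b(0)=0$, and $a(0)=1$ by \eqref{outer}; thus $S(0)=\1$. As $K(0)$ is scalar, $B(0,t,0)=K(0)$ in both cases, and Lemma \ref{mirror} applies.

Now let $\varphi\in\cD$, with $a,b$ given by \eqref{double}. By Lemma \ref{direct}, \eqref{outer} holds, and $m^0$ solves the problem \eqref{jump} for $t=0$ and $x\ge0$, with reconstructed potential $\varphi$. Let $\chi$ be an even cut-off equal to $1$ near $0$. Then $b_n=\chi(k/n)b$ is admissible, and $\log(1+|b_n|^2)\to\log(1+|b|^2)$ in $H^1(\RR)$. So $a_n\to a$ uniformly. Since $b=O(|k|^{-3})$, we get $(1+|k|)(r_n-r)\to0$ in $L^1\cap L^\infty$. By (R1), $u_n(\cdot,0)\to\varphi$ in $C^1[0,\ell]$.

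The last statement follows by interpolation between the $L^\infty$ decay and the $H^2$ bound in (R2).
\end{proof}

\subsection{Effect of a reflected high frequency wave}

We now add to the scattering data a large bump at frequency $N$, together with its mirror image. It describes a wave which is outside $(0,\ell)$ at times $\pm T$ and hits the wall in between. Its passage shifts the phase of the remaining data, as in \cite{ZM}. Because of the folding symmetry this shift is even in $k$, so its first nonconstant term is proportional to $k^2$, which is a translation in time. Using a large auxiliary solution that starts and ends near rest is in the spirit of Coron's return method \cite{Co}.

Let $\cC_T\subset X\times X$ be the closure of the set of pairs $(u(\cdot,-T),u(\cdot,T))$, where $u$ is admissible.

\begin{prop}\label{accel}
There is an absolute constant $\delta>0$ such that $\cC_{(1+\delta)T}\subset\cC_T$ for all $T>0$.
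\end{prop}
\begin{proof}
{\it The new data.} Fix a nonzero $\chi\in C_c^\infty((1,2))$ with $\chi\ge0$, and let
\[
\omega(\kappa)=\frac1{2\pi}\,\mathrm{p.v.}\!\int\chi(y)^2\Big(\frac1{y-\kappa}+\frac1{y+\kappa}\Big)dy\,.
\]
This function is smooth and even. Near $0$,
\[
\omega(\kappa)=\omega_0+\omega_2\kappa^2+O(\kappa^4)\,,\qquad \omega_j=\frac1\pi\int\frac{\chi(y)^2}{y^{j+1}}\,dy>0\,.
\]
Multiplying $\chi$ by a constant, we arrange that $|\omega'|\le4$ on $[-2,2]$. We set $\delta=\omega_2/4$.

Let $b$ be admissible, with associated $a$, $r$ and $u$. Let $N\to\infty$ through the values for which $TN^2\omega_0\in2\pi\ZZ$ and $\operatorname{supp}b\subset(-N,N)$. Define
\[
L(k)=TN^2\chi(k/N)^2\,,\qquad c(k)=\sqrt{e^{L(k)}-1}\,,\qquad b_N(k)=b(k)+c(k)+f(-k)c(-k)\,.
\]
The function $y\mapsto\operatorname{sgn}(y)\sqrt{e^{y^2}-1}$ is smooth and $f(k)f(-k)=1$, so $b_N$ is admissible. Denote the associated objects by $a_N,r_N,m_N,u_N$. It suffices to prove that
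\begin{equation}\label{goal}
u_N(\cdot,\pm T)\longrightarrow u(\cdot,\pm(1+\delta)T)\qquad\text{in }C^1[0,\ell]\,.
\end{equation}
The three terms of $b_N$ have disjoint supports. So $\arg a_N=\arg a+\vartheta_++\vartheta_-$ on $\RR$, where
\[
\vartheta_\pm(k)=-\frac1{2\pi}\,\mathrm{p.v.}\!\int\frac{L(\pm y)}{y-k}\,dy\,,\qquad
\Omega(k):=\vartheta_-(k)-\vartheta_+(k)=TN^2\omega(k/N)\,.
\]

{\it Conjugation.} Take $t=T$ and $x\in[0,\ell]$. As in \cite{DZ}, replace $m_N$ by $m_NA^{\sigma_3}$, where
\[
A(k)=\exp\Big(\frac1{2\pi i}\int\frac{L(-y)}{y-k}\,dy\Big)\,.
\]
This does not change the limit in \eqref{rec}. The boundary values of $A$ satisfy $A_+/A_-=e^{L(-k)}$ and $A_+A_-=e^{2i\vartheta_-}$. Put
\begin{equation}\label{p}
p=r_Ne^{2i\vartheta_-+2i\theta}=\frac{b_N}{|a_N|}\,e^{-i\arg a}\,e^{i\Theta}\,,\qquad \Theta=2kx+4k^2T+\Omega(k)\,.
\end{equation}
On $[-2N,-N]$ we have $1-|r_N|^2=e^{-L(-k)}$. So the new jump is
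\[
\mat{1}{0}{p}{1}\mat{1}{-\bar p}{0}{1}\ \text{ on }[-2N,-N]\,,\qquad
\mat{1}{-\bar p}{0}{1}\mat{1}{0}{p}{1}\ \text{ elsewhere.}
\]
Write $p=p_-+p_0+p_+$, with supports in $[-2N,-N]$, $\operatorname{supp}b$ and $[N,2N]$ respectively. The jump is then $F_-J_0F_+$, where
\[
F_-=\mat{1}{0}{p_-}{1}\mat{1}{-\bar p_+}{0}{1},\quad
J_0=\mat{1-|p_0|^2}{-\bar p_0}{p_0}{1},\quad
F_+=\mat{1}{0}{p_+}{1}\mat{1}{-\bar p_-}{0}{1}.
\]

{\it Removal of the high frequencies.} On $[N,2N]$,
\[
\frac{b_N}{|a_N|}=\sqrt{1-e^{-L}}=g\big(\sqrt T\,N\chi(k/N)\big)\,,\qquad g(y)=\operatorname{sgn}(y)\sqrt{1-e^{-y^2}}\,.
\]
The function $g$ and all its derivatives are bounded. The $k$-derivatives of $N\chi(k/N)$ of positive order are bounded uniformly in $N$. Hence the amplitude $p_+e^{-i\Theta}$ and all its derivatives are bounded uniformly in $N$, and the same holds for $p_-e^{-i\Theta}$. With $\kappa=k/N$, we have for large $N$
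\[
\pm\Theta'(k)=\pm\big(2x+TN(8\kappa+\omega'(\kappa))\big)\ge3TN\qquad\text{if }\pm\kappa\in[1,2]\,,
\]
and the higher derivatives of $\Theta$ are bounded there uniformly in $N$. Repeated integration by parts gives, for all $j$ and $M$,
\begin{equation}\label{nonstat}
\int k^jp_\pm(k)e^{-i\xi k}dk=O\big((N+|\xi|)^{-M}\big)\qquad\text{if }\pm\xi\le2TN\,.
\end{equation}

Let $\zeta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define $\tilde p_\pm$ by multiplying the Fourier transform of $p_\pm$ by $\zeta(\pm\xi/(TN))$. Then $\tilde p_\pm$ is holomorphic and rapidly decreasing in $\pm\im k>0$. By \eqref{nonstat} and $\partial_xp_\pm=2ikp_\pm$,
\[
|p_\pm-\tilde p_\pm|+|\partial_x(p_\pm-\tilde p_\pm)|\le C_MN^{-M}(1+k^2)^{-1}\,.
\]
Define $\tilde F_\pm$ like $F_\pm$, with $\tilde p_+,\tilde p_-$ in place of $p_+,p_-$. These matrices have determinant one, extend holomorphically to $\pm\im k>0$, and tend rapidly to $\1$ there. On $\RR$ they are $O(1)$ and their $x$-derivatives are $O(N)$.

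Now put $n=m_NA^{\sigma_3}\tilde F_+^{-1}$ for $\im k>0$ and $n=m_NA^{\sigma_3}\tilde F_-$ for $\im k<0$. Then $2ik\,n_{12}\to u_N(x,T)$ as $k\to\infty$, and the jump of $n$ is
\[
(\tilde F_-^{-1}F_-)\,J_0\,(F_+\tilde F_+^{-1})=J_0+o(1)\qquad\text{in }C^1([0,\ell];L^1\cap L^\infty)\,.
\]

{\it The limit.} On the fixed compact set $\operatorname{supp}b$, we have $p_0=re^{i\Theta}$ and
\[
\Theta=2kx+4k^2(1+\delta)T+TN^2\omega_0+O(N^{-2})\,.
\]
Since $TN^2\omega_0\in2\pi\ZZ$, the matrix $J_0$ converges in the same norm to the jump defining $u$ at time $(1+\delta)T$. By (R1), this proves \eqref{goal} at time $T$.

At $t=-T$, use $L(y)$ in place of $L(-y)$ in $A$. Then \eqref{p} holds with $\vartheta_+$ in place of $\vartheta_-$ and with $\Theta=2kx-4k^2T-\Omega(k)$. The intervals $[N,2N]$ and $[-2N,-N]$ exchange roles, and the same argument gives the other half of \eqref{goal}.
\end{proof}

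\begin{prop}\label{repulsive}
For $\nu=1$ and $\lambda\in[0,\infty]$, property {\rm(A)} holds, with free trajectories.
\end{prop}
\begin{proof}
Let $u$ be admissible and $T_n=(1+\delta)^nT$. By time translation and Proposition \ref{accel},
\[
(u(\cdot,0),u(\cdot,T_n))\in\cC_{T_n/2}\subset\cC_{T/2}\,.
\]
The set $\cC_{T/2}$ is closed. By Lemma \ref{admissible} it contains $(u(\cdot,0),0)$, and therefore all of $X\times\{0\}$. This implies (A).
\end{proof}

\subsection{Attractive walls and B\"acklund transformation}\label{attractive}

Let now $\lambda=-\mu<0$. Such a wall carries bound states, which do not disperse. We use a B\"acklund transformation which changes the sign of the wall parameter.

Let $0<p<\mu$. Let $v$ be a classical solution of \eqref{nls}, and let $\psi\ne0$ solve its Lax pair at $k=ip/2$. Then $\eta=\psi_1/\psi_2\in\CC\cup\{\infty\}$ satisfies
\begin{equation}\label{ric}
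\eta_x=p\eta+v-\bar v\eta^2\,,
\end{equation}
and $|\psi_1|^2-|\psi_2|^2$ increases with $x$. The classical Darboux transform \cite{MS}
\begin{equation}\label{darboux}
\tilde v=v+d\,,\qquad d=\frac{2p\,\eta}{1-|\eta|^2}\,,
\end{equation}
solves \eqref{nls} wherever $|\eta|\ne1$. At fixed time, substitution shows that $(v,\eta)\mapsto(\tilde v,1/\bar\eta)$ is an involution on the pairs satisfying \eqref{ric} with $|\eta|\neq1$.

\begin{lem}\label{flip}
Let $v$ be a piecewise free trajectory for the wall parameter $\mu$. Let $\eta$ solve \eqref{ric} at $t=0$, with $|\eta(0)|^2=(\mu+p)/(\mu-p)$. Then $\eta$ extends to later times with the same two properties, in such a way that $\tilde v$ is a trajectory for the wall parameter $-\mu$.
\end{lem}
\begin{proof}
Define $\psi$ by solving $\psi_t=V\psi$ along $x=0$, with $v_x$ replaced by $\mu v$, and then solving $\psi_x=U\psi$. Along $x=0$, the diagonal of $V$ is imaginary, $V_{12}=i(p+\mu)v$ and $V_{21}=i(p-\mu)\bar v$. So $(\mu-p)|\psi_1|^2-(\mu+p)|\psi_2|^2$ is constant there, hence zero. Thus $|\eta(0,t)|$ is constant, and $|\eta|>1$ for all $x\ge0$ by monotonicity.

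At $x=0$, equations \eqref{ric} and \eqref{darboux} give $d=(p-\mu)\eta$ and $d_x=-\mu d-2\mu v$. If $v$ is classical, it follows that $\tilde v_x=-\mu\tilde v$ at $x=0$, and $\tilde v$ is a trajectory.

In general, each free piece of $v$ is a limit in $C_tX$ of classical ones: take initial data in the domain of the generator of $e^{-itH}$ on $Y$, which give solutions in $C_tH^3\cap C^1_tH^1$. With the initial value of $\psi$ at $x=0$ fixed, the map $v\mapsto\tilde v$ is continuous in $C_tX$. Limits of trajectories in this space are trajectories.
\end{proof}

\begin{prop}\label{attr}
For $\nu=1$ and $\lambda<0$, property {\rm(A)} holds.
\end{prop}
\begin{proof}
Say that $p\in(0,\mu)$ is {\it allowed} for $u_0\in X$ if \eqref{ric}, with $v=u_0$, has a solution such that $|\eta|<1$ on $[0,\ell]$ and $|\eta(0)|^2=(\mu-p)/(\mu+p)$. This is an open condition on $(u_0,p)$.

Every $u_0$ has an allowed value. Indeed, solve \eqref{ric} backwards from $\eta(\ell)=c$ with $|c|<1$. The solution stays in the open unit disc for all $p\in[0,\mu]$. Choose $c$ so that $\eta(0)\ne0$ when $p=\mu$. Then $|\eta(0)|^2-(\mu-p)/(\mu+p)$ is negative at $p=0$ and positive at $p=\mu$.

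Let $p$ be allowed for $u_0$, and let $(v_0,1/\bar\eta)$ be the image of $(u_0,\eta)$ under the involution. By Proposition \ref{repulsive} and Lemma \ref{reduction}, a piecewise free trajectory for the wall parameter $\mu$ steers $v_0$ to $0$ in any given time. By Lemma \ref{flip}, $u_0$ is steered in the same time to a Darboux transform of $0$. Up to a constant phase, this is
\[
q_p(x)=\frac{p}{\sinh p(x+x_p)}\,,\qquad e^{2px_p}=\frac{\mu+p}{\mu-p}\,.
\]
As $p\to\mu$, we have $q_p\to0$ in $X$. Choose $p_*\in(p,\mu)$ such that $e^{i\gamma}q_{p_*}\in O'$ for all real $\gamma$.

By the involution, every $p'\in(0,\mu)$ is allowed for $q_{p'}$. By openness and compactness, there is a finite chain $p=p_0<\dots<p_n=p_*$ such that $p_{j+1}$ is allowed for $q_{p_j}$. Spending the time $T/(n+1)$ on each step, we steer $u_0$ into $O'$ in time $T$.
\end{proof}

\section{Application to the focusing equation: the Cauchy problem in the space direction}\label{sec:foc}

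In this section $\nu=-1$ and $\lambda$ is arbitrary. For the linear equation, a known method is to let the solution become smooth, to cut off its Cauchy data at the wall, and to solve in the $x$ direction \cite{LT,MRR}. We show that each step can be carried out for the focusing equation, with no restriction on the size.

\subsection{Analytic solutions from the mirror image method}

\begin{prop}\label{analytic}
For $\varphi\in\cD$, there is a real analytic solution $u$ of \eqref{nls} on $\RR\times(0,\infty)$ which satisfies the wall condition and tends to $\varphi$ in $C^1[0,\ell]$ as $t\to0$.
\end{prop}
\begin{proof}
Choose $R$ so large that $f^{\pm1}$ have no poles in $|k|\ge R$ and $a$ has no zeros in $\{|k|\ge R,\ \im k\ge0\}$. Put $P=s\Lambda_\pm$ for $|k|>R$ and $\pm\im k>0$. This is a unitary datum. By Lemmas \ref{direct}(i) and \ref{zhou}, $w$ is regular for all real $(x,t)$.

For $t=0$ and $x\ge0$, Lemma \ref{direct}(ii) shows that the solution is given by $\Phi=\Psi_0s^{-1}$, and that $u(x,0)=\varphi(x)$. Since $r=O(|k|^{-3})$ on $\RR$, (R1) gives the convergence as $t\to0$.

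For $t>0$ we deform the problem. Multiply $P$ on the right by
\[
\mat{1}{0}{-r}{1}\ \text{ for }0<\arg k<\frac\pi4\,,\qquad
\mat{1}{-ab^*}{0}{1}\ \text{ for }\frac{3\pi}4<\arg k<\pi\,,
\]
where $|k|>R$, and modify it in the lower half-plane so as to keep it unitary. In these two sectors, $re^{2i\theta}$ and $ab^*e^{-2i\theta}$ respectively are
\[
O\big(|k|^{-1}\exp\big((C-8t|\operatorname{Re}k|)\,|\im k|\big)\big)\,,
\]
locally uniformly in $x$. So the new problem has the same $\Phi$ and the same $u$.

The new datum equals $s$ in the first sector and $sSa^{-\sigma_3}$ in the second. It has no jump on $(R,\infty)$. On $(-\infty,-R)$ its jump is $|a|^{-2\sigma_3}=\1+O(k^{-6})$, so $w$ does not depend on $(x,t)$ there. On the four oblique rays $w$ has Gaussian decay, uniformly in a complex neighbourhood of any real $(x,t)$ with $t>0$. By Lemma \ref{zhou} and (R1), $u$ is a real analytic solution for $t>0$, and $\Phi$ solves its Lax pair.

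Return to the original $P$. Take $D=D_\pm$ outside the disc and $D=\1$ inside. By \eqref{key} and \eqref{double}, $P(k)D(k)K(k)P(-k)^{-1}=K(k)$. Therefore
\[
B(x,t,k)=\Phi(x,t,k)\,K(k)\,\Phi(-x,t,-k)^{-1}\,.
\]
This is entire, and $B(0,t,0)=K(0)$ because $K(0)$ is scalar. Lemma \ref{mirror} gives the wall condition.
\end{proof}

\subsection{Global solution for Gevrey Cauchy data}

A function is of Gevrey class $3/2$ if $\sup|g^{(n)}|\le C^{n+1}n!^{3/2}$ for all $n$. This class contains cut-off functions. We use the spectral transform of the time part of the Lax pair, as in Fokas, Its and Sung \cite{FIS}. Its jumps on the imaginary axis get multiplied by $e^{\pm2ikx}$, and Gevrey regularity compensates for this growth.

\begin{prop}\label{sideways}
Let $g_0,g_1:\RR\to\CC$ be compactly supported and of Gevrey class $3/2$. There is a smooth solution $u$ of the focusing equation on $\RR^2$ such that $u(0,t)=g_0(t)$ and $u_x(0,t)=g_1(t)$.
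\end{prop}
\begin{proof}
Let $Q_j$ be the matrix $Q$ built from $g_j$. Let $V(t,k)$ be given by \eqref{lax} with $Q_0,Q_1$ in place of $Q,Q_x$. Let $\Phi_\pm(t,k)$ be the solutions of $\Phi_t=V\Phi$ equal to $e^{-2ik^2t\sigma_3}$ for large $\pm t$. They are entire in $k$, and
\[
\Phi_-=\Phi_+\mat{\mathfrak a}{-\mathfrak b^*}{\mathfrak b}{\mathfrak a^*}.
\]

{\it Estimates.} Let $[t_0,t_1]$ be any interval containing the supports in its interior. On this interval, use the Banach algebra norm
\[
\|g\|=\sum_{n\ge0}\frac{\sup|g^{(n)}|}{M^n\,n!^{3/2}}\,,
\]
with $M$ so large that $g_0,g_1,g_0',g_1'$ have finite norm. Consider the gauge transformation
\[
Z=\1-\frac{i\sigma_3Q_0}{2k}+\frac{Q_1}{4k^2}\,.
\]
The terms of order $k^2$, $k$ and $1$ in $VZ+2ik^2Z\sigma_3$ cancel. So, for large $|k|$,
\[
Z^{-1}(VZ-Z_t)=-2ik^2\sigma_3+E\,,\qquad\|E\|=O(1/|k|)\,.
\]
Near $t_0$ and $t_1$ we have $Z=\1$ and $E=0$. The first column $y$ of $Z^{-1}\Phi_-e^{2ik^2t\sigma_3}$ satisfies
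\[
y(t)=\begin{pmatrix}1\\0\end{pmatrix}+\int_{t_0}^t\mat{1}{0}{0}{e^{4ik^2(t-\tau)}}E(\tau)y(\tau)\,d\tau\,.
\]
Since $Ey$ vanishes near $t_0$, derivatives in $t$ commute with this convolution. Its kernel is bounded for $\im k^2\ge-1$. In that region, the Neumann series gives $\|y-(1,0)^T\|=O(1/|k|)$. The same argument, started from $t_1$, applies to the second column of $Z^{-1}\Phi_+e^{2ik^2t\sigma_3}$.

Near $t_1$ we have $y=(\mathfrak a,\mathfrak b\,e^{4ik^2t})^T$. Hence $\mathfrak a=1+O(1/k)$ for $\im k^2\ge-1$, and
\[
|\mathfrak b\,e^{4ik^2t_1}|\,|4k^2|^n\le CM^nn!^{3/2}\qquad\text{for all }n\,.
\]
Optimising over $n$, we find that $\rho=\mathfrak b/\mathfrak a$ satisfies
\begin{equation}\label{gevrey}
|\rho(k)|\le Ce^{-c|k|^{4/3}}\qquad\text{for }|\im k^2|\le1\text{ and }|k|\text{ large.}
\end{equation}
By Cauchy's estimate, $\rho'$ satisfies a bound of the same form on $\RR\cup i\RR$.

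{\it The solution.} For $R$ large and $|k|>R$, put
\[
P=\mat{1}{0}{\rho}{1}\ \text{ if }\im k^2>0\,,\qquad P=\mat{1}{-\rho^*}{0}{1}\ \text{ if }\im k^2<0\,.
\]
This is a unitary datum. On the four rays $k^2$ is real, so $|e^{\pm2i\theta}|\le e^{2|k||x|}$. By \eqref{gevrey}, Lemma \ref{zhou} applies on all of $\RR^2$ and gives a smooth solution $u$.

At $x=0$, the estimates above show that $\Phi_+Pe^{2ik^2t\sigma_3}=\1+O(1/k)$ for $\im k^2\geq0$. The same holds for $\im k^2\le0$ by unitarity. By uniqueness, $\Phi(0,t,k)=\Phi_+(t,k)$. So $V(t,k)$ is the time Lax matrix of $u$ at $x=0$. Comparing the $(1,2)$ entries gives $u=g_0$ and $u_x=g_1$ there.
\end{proof}

\begin{prop}\label{focusing}
For $\nu=-1$ and every $\lambda$, property {\rm(A)} holds.
\end{prop}
\begin{proof}
By Proposition \ref{analytic}, there are an analytic solution $v$ obeying the wall condition and a time $\tau>0$ such that $v(\cdot,\tau)\in O$. Let $\chi$ be a cut-off of Gevrey class $3/2$, equal to $1$ near $\tau$ and with compact support in $(0,\tau+T)$. Apply Proposition \ref{sideways} to $g_0=\chi\,v(0,\cdot)$ and $g_1=\chi\,v_x(0,\cdot)$. The resulting solution $u$ obeys the wall condition.

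For $t$ near $\tau$, the difference $u-v$ has zero Cauchy data at $x=0$. Extend it by zero to $x<0$. By Lemma \ref{uc}, $u(x,\tau)=v(x,\tau)$ for $x\ge0$. In the same way, $u(x,\tau+T)=0$ for $x\ge0$.
\end{proof}

\section{Global exact controllability in arbitrary time}\label{sec:main}

We can now state the main result.

\begin{prop}\label{main}
Let $\nu=\pm1$, $\lambda\in\RR\cup\{\infty\}$, $\ell>0$ and $T>0$. Let $u_0,u_1\in H^1(0,\ell)$, vanishing at $0$ if $\lambda=\infty$. There is a control $h\in C[0,T]$ for which \eqref{nls}--\eqref{bc} has a unique solution $u\in C([0,T];H^1(0,\ell))$ with $u(\cdot,0)=u_0$, and this solution satisfies $u(\cdot,T)=u_1$.
\end{prop}
\begin{proof}
Property (A) holds by Propositions \ref{repulsive}, \ref{attr} and \ref{focusing}. Apply Lemma \ref{reduction}. Uniqueness was shown in Section \ref{sec:control}.
\end{proof}

As a consequence, for $H^1$ states, the control time in Laurent's theorem on the circle \cite{L1} can be chosen arbitrarily.

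\begin{prop}
Let $\nu=\pm1$, $T>0$, and let $\mathcal O$ be a nonempty open subset of $\mathbb T=\RR/\ell\ZZ$. For all $u_0,u_1\in H^1(\mathbb T)$, there are $F\in C([0,T];L^2(\mathbb T))$, supported in $\mathcal O\times[0,T]$, and $u\in C([0,T];H^1(\mathbb T))$ such that
\[
iu_t+u_{xx}=2\nu|u|^2u+F\,,\qquad u(\cdot,0)=u_0\,,\qquad u(\cdot,T)=u_1\,.
\]
\end{prop}
\begin{proof}
We may assume that $[-\epsilon,\epsilon]\subset\mathcal O$, with $\epsilon<\ell/2$. Proposition \ref{main} on $(-\epsilon,\ell+\epsilon)$, with $\lambda=0$, gives a trajectory $v$ joining the periodic lifts of $u_0$ and $u_1$. Take $\chi\in C_c^\infty((-\epsilon,\ell+\epsilon))$ with $\sum_n\chi(x+n\ell)=1$, and put $u(x,t)=\sum_n(\chi v)(x+n\ell,t)$. Then $u$ has the required end states and equals $v$ on a neighbourhood of $[\epsilon,\ell-\epsilon]$. The force $F$ defined by the equation involves only $v$ and $v_x$, so it lies in $C([0,T];L^2)$.
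\end{proof}

\section{Conclusions and outlook}

The cubic Schr\"odinger equation on an interval has no minimal control time, whatever the size of the states. The mirror image method turns the wall condition into a symmetry of the scattering data, and this symmetry leaves enough freedom to build large controls. In the defocusing case it is also the reason why a passing wave acts as a translation in time.

Several questions are left open. We have no bound on the size of the control, since Proposition \ref{open} relies on compactness, and we have not treated states that are only in $L^2$. It would be natural to extend the result to walls described by time-dependent reflection matrices, such as the continuous analogues of those of \cite{CC}. Finally, Sections \ref{sec:mirror} to \ref{sec:foc} use integrability throughout, so they do not cover other nonlinearities or higher dimensions.

\end{document}
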